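\documentclass[reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb,mathrsfs}
\allowdisplaybreaks

\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\ave}[1]{\langle #1\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\len}{\operatorname{len}}

\swapnumbers \numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}

\begin{document}

\title[A power saving for Walsh--Fourier series]{Dyadic domination of modulated variation operators, and convergence of Walsh--Fourier series in $L(\log L)^\alpha$ with $\alpha<1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
There is an $\alpha<1$ such that the Walsh--Fourier series of every function in $L(\log L)^\alpha$ converges almost everywhere. More generally, the $q$-variation of the truncations of a maximally modulated dyadic singular integral is dominated pointwise by a sparse sum of $L(\log L)^\alpha$ averages. This gives weighted endpoint inequalities, and shows that the weak $L^p$ norm of the Walsh--Carleson operator is $O((p-1)^{-\alpha})$.
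\end{abstract}

\maketitle

\section{Introduction}

The partial sums $S_Nf$ of the Walsh--Fourier series satisfy the following estimate, due to Sj\"olin \cite{Sj} for indicator functions and to Sj\"olin and Soria \cite{SS} in general:
\begin{equation}\label{eq:classical}
 \big\|\sup_N|S_Nf|\big\|_{L^{1,\infty}}\lesssim\|f\|_1\log\Big(e+\frac{\|f\|_\infty}{\|f\|_1}\Big).
\end{equation}
As in Antonov's theorem \cite{An} for trigonometric series, it yields almost everywhere convergence in $L\log L\log\log\log L$. Di Plinio \cite{DP} strengthened \eqref{eq:classical} to a weak $L^p$ bound of order $(p-1)^{-1}$, and a recent preprint \cite{OA} reaches the class $L\log L$ for trigonometric series. All these results involve the first power of the logarithm. On the other side, Konyagin \cite{Ko} for trigonometric series and Bochkarev \cite{Bo} for Walsh series showed that divergence occurs if $\log L$ is replaced by roughly $(\log L)^{1/2}$.

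We prove that, for the Walsh system, the critical power of the logarithm is strictly less than one. The result takes the form of a domination theorem. Hyt\"onen, Lacey and P\'erez \cite{HLP} dominated the $q$-variation of a singular integral by positive dyadic operators, starting from a weak $(1,1)$ bound. That bound fails once a supremum over modulations is taken. It has to be replaced by an Orlicz estimate, which then determines the averages in the dominating operator; see Di Plinio and Lerner \cite{DPL}. Our work goes into this Orlicz estimate.

Let $W_N$ be the Walsh--Paley functions, and let $\Delta_I$ be the martingale difference on a dyadic interval $I\subseteq[0,1)$. Given any numbers $|\varepsilon(I,m)|\le1$, we consider
\begin{equation}\label{eq:def}
\begin{split}
 T^N_jf&:=\sum_{|I|>2^{-j}}\varepsilon\big(I,\lfloor N|I|\rfloor\big)\Delta_I(W_Nf),\\
 \V_qf(x)&:=\sup_{N\ge0}\big\|(T^N_jf(x))_{j\ge0}\big\|_{V^q},
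\end{split}
\end{equation}
where $\|(y_j)\|_{V^q}$ is the supremum of $(\sum_i|y_{j_{i+1}}-y_{j_i}|^q)^{1/q}$ over increasing sequences $(j_i)$. For $\varepsilon(I,m)=m\bmod2$, Paley's identity says that $S_Nf=W_NT^N_jf$ for large $j$. Thus $\sup_N|S_Nf|\le\V_qf$ in this case.

Section \ref{sec:dom} reduces the domination of $\V_q$ to an inequality for martingales modulated by the characters of $\F_2^K$, which is proved in Sections \ref{sec:var}--\ref{sec:it}. The applications are in Section \ref{sec:cor}. The one deep result that we quote is the polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao \cite{GGMT}. Our exponent $\alpha$ is very close to $1$, and we do not determine the best one. The proof uses linear algebra over $\F_2$ throughout and does not cover trigonometric series.

One step, Lemma \ref{lem:dual}, is a form of approximate duality. The use of the Freiman--Ruzsa theorem for this purpose goes back to Ben-Sasson, Lovett and Ron-Zewi (see \cite{BLR}), and polynomial bounds for approximate duality have recently appeared in \cite{LE}. We include a proof of the version that we need.

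\section{The dyadic domination theorem for modulated variation operators}\label{sec:dom}

We write $\ave{f}_I$ for the average on $I$, and $I_j(x)$ for the dyadic interval of length $2^{-j}$ containing $x$. Let
\[
 \Phi(t):=t\log^\alpha(e+t),\qquad \|f\|_{\Phi,Q}:=\inf\{\lambda>0:\ave{\Phi(|f|/\lambda)}_Q\le1\}.
\]
A family $\mathcal S$ of dyadic intervals is \emph{sparse} if its members $Q$ have pairwise disjoint subsets $E(Q)$ with $|E(Q)|\ge\frac12|Q|$.

\begin{theorem}\label{thm:dom}
There is an absolute constant $\alpha\in(0,1)$ with the following property. For $q>2$ and $f\in L(\log L)^\alpha[0,1)$, there is a sparse family $\mathcal S$ such that, almost everywhere,
\[
 \V_qf\le C_q\sum_{Q\in\mathcal S}\|f\|_{\Phi,Q}1_Q.
\]
\end{theorem}

We deduce it from the following estimate.

\begin{proposition}\label{prop:local}
There is an absolute constant $\alpha_0\in(0,1)$ such that, if $\|f\|_1\le1$ and $\|f\|_\infty\le2^n$ with $n\ge1$, then
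\[
 |\{\V_qf>C_qA^9n^{\alpha_0}\}|\le5/A,\qquad A\ge2,\quad q>2.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:dom}]
Fix $\alpha\in(\alpha_0,1)$, and let $\|f\|_{\Phi,[0,1)}\le1$. Let $f_0$ be the part of $f$ where $|f|\le2$, and $f_i$ the part where $2^{2^{i-1}}<|f|\le2^{2^i}$. Then $\|f_i\|_1\le C2^{-i\alpha}$. Apply the proposition to $C^{-1}2^{i\alpha}f_i$ with $n=2^{i+1}$ and $A=40(i+1)^2$, and sum over $i$. This gives $\V_qf\le C_q$ outside a set of measure $\frac14$.

Let $\V^Q$ be defined like $\V_q$, using only the intervals $I\subseteq Q$. It is a rescaled operator of the form \eqref{eq:def}, so
\[
 |\{\V^Qf>C_q\|f\|_{\Phi,Q}\}|\le\tfrac14|Q|.
\]
We now use Lacey's stopping argument \cite{La}. Let $\V^Q_jf$ involve only the truncations up to level $j$; it is constant on intervals of length $2^{-j}$. Take the maximal $P\subsetneq Q$ such that $\ave{|f|}_P>4\ave{|f|}_Q$, or $\V^Q_jf>C_q\|f\|_{\Phi,Q}$ on $P$, where $|P|=2^{-j}$. Their total length is at most $\frac12|Q|$. The term of \eqref{eq:def} that belongs to the parent of $P$ is at most $4\ave{|f|}_Q$. Hence
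\[
 \V^Qf\le(C_q+4)\|f\|_{\Phi,Q}1_Q+\sum_P\V^Pf,
\]
and iteration gives the theorem.
\end{proof}

We turn to Proposition \ref{prop:local}. We may take $f$ real. By monotone convergence it suffices to consider $N<2^M$ and $j\le M$, and then we may assume that $f$ is constant on dyadic intervals of length $2^{-M}$. The frequencies form the vector space $\F_2^M$ under digitwise addition. Put
\[
 a_I(N):=\ave{fW_N}_I,\qquad a_j(N):=a_{I_j(x)}(N).
\]
For a sequence $a$, let $J_\lambda(a)$ be the largest $R$ for which there are $j_0<\dots<j_R$ with $|a_{j_i}-a_{j_{i-1}}|>\lambda$ for all $i$. Let $c\in(0,1)$ be the constant of Theorem \ref{thm:var} below.

\begin{lemma}\label{lem:jump}
Let $0<\eta\le1$. Outside a set of measure $4/A$, for all $N$,
\[
 \max_j|a_j(N)|\le A,\qquad J_{4\eta}(a(N))\lesssim A^8\eta^{-5}n^{1-c}.
\]
\end{lemma}

\begin{proof}
The maximal dyadic intervals $B$ with $\ave{|f|}_B>A$ have total length at most $1/A$. Let $h=|f|/\ave{|f|}_B$ on each $B$, and $h=1$ elsewhere. Then $\prob:=h\,dx$ is a probability measure, $h\le2^n$, and $f=2A\varphi h$ with $|\varphi|\le1$. We use the dyadic filtration stopped at the intervals $B$. Its atoms satisfy $\prob(I)=|I|$ and $a_I(N)=2A\,\E(\varphi W_N|I)$.

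The first step is an adapted version of Chang's lemma \cite{Ch}. Go through these atoms $I$ from large to small. At $I$, start from the span of the frequencies below $1/|I|$ and those chosen at the ancestors of $I$. As long as some $N$ with $|a_I(N)|>\eta$ lies outside the current span, choose it and add it to the span. With sums over the chosen pairs $(I,N)$, let
\[
 \psi_{I,N}:=\operatorname{sgn}(a_I(N))W_N1_I,\qquad X:=\sum\psi_{I,N},\qquad\nu:=\sum1_I.
\]
A non-empty product of distinct $\psi_{I,N}$ has Lebesgue integral zero, since it is either zero or, up to sign, a non-constant Walsh function on the smallest interval involved. So $\int\prod(1\pm t\psi_{I,N})=1$, which gives $\int e^{t|X|-t^2\nu}\le2$ for $0<t\le\frac12$. By Jensen's inequality, $\E(t|X|-t^2\nu)\le2n$. Therefore
\[
 \eta\,\E\nu\le\int fX\le2A\,\E|X|\le2At\,\E\nu+4An/t.
\]
Taking $t=\eta/(4A)$ shows that $\prob(\nu>d)\le1/A$ for $d:=\lceil32A^3\eta^{-2}n\rceil$.

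Define $\theta(y)\in\F_2^d$ by $(-1)^{\theta_i(y)}=W_N(y)$, where $N$ is the $i$th frequency chosen along the intervals containing $y$, and $\theta_i(y)=0$ if there is none. Let $m_j(\xi)$ be the $\prob$-martingale generated by $\varphi(-1)^{\xi\cdot\theta}$. Suppose that $x\notin\bigcup B$ and $\nu(x)\le d$, and let $I\ni x$ be the largest interval, if any, with $|a_I(N)|>\eta$. Then $W_N=\pm(-1)^{\xi\cdot\theta}$ on $I$ for some $\xi\in\F_2^d$. Hence, at $x$,
\[
 J_{4\eta}(a(N))\le1+\max_\xi J_{4\eta}(2Am(\xi)).
\]

Let $\sigma_0=0$, and let $\sigma_{i+1}$ be the first $j>\sigma_i$ with $2A\max_\xi|m_j(\xi)-m_{\sigma_i}(\xi)|>\eta$, or $M$ if there is none. Adjoin a random sign with conditional mean $\varphi$. At each true stop, the conditional law of the pair formed by $\theta$ and this sign has moved by more than $\eta/(2A)$ in $\ell^1$. By Pinsker's inequality and the chain rule for entropy, the expected number of true stops is at most $16A^2\eta^{-2}d$. So there are at most $K:=\lceil16A^3\eta^{-2}d\rceil\lesssim A^6\eta^{-4}n$ of them, except with probability $1/A$. In that case
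\[
 \eta J_{4\eta}(2Am(\xi))\le A\sum_{i<K}|m_{\sigma_{i+1}}(\xi)-m_{\sigma_i}(\xi)|.
\]
As $d\le K$, Theorem \ref{thm:var} bounds the last sum by $CAK^{1-c}$ for all $\xi$, except with probability $1/A$. Finally, $\prob$ is Lebesgue measure outside $\bigcup B$.
\end{proof}

\begin{lemma}\label{lem:mart}
Let $(a_j)$ be a finite dyadic martingale on an interval $I$, and $(T_j)$ its transform by predictable multipliers bounded by $1$. Let $\lambda,t>0$. Outside a set of measure $e^{-t}|I|$, for all $j$,
\[
 \|(T_i)_{i\le j}\|_{V^q}\lesssim_q\lambda(1+t)+\big(\lambda+\max_{i\le j}|a_i|\big)J_\lambda\big((a_i)_{i\le j}\big).
\]
\end{lemma}

\begin{proof}
Let $\sigma_0$ be the initial time, and $\sigma_{i+1}$ the first time after $\sigma_i$ with $|a_j-a_{\sigma_i}|>\lambda$, or the final time if there is none. Let $\tau_i$ be the smaller of $\sigma_{i+1}$ and the first $j\ge\sigma_i$ with $|a_{j+1}-a_j|>2\lambda$. It is a stopping time because the martingale is dyadic, and $\tau_i\ge\sigma_{i+1}-1$. On $[\sigma_i,\tau_i]$ the steps are at most $2\lambda$, and $|a_j-a_{\sigma_i}|\le3\lambda$. Let $Y_i$ be the $q$-variation of $T$ on this interval.

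L\'epingle's inequality \cite{Le} states that $\big\|\|(g_j)\|_{V^q}\big\|_2\le C_q\sup_j\|g_j\|_2$ for martingales $g$ and $q>2$. So, from any stopping time in $[\sigma_i,\tau_i]$ on, the remaining variation exceeds $C_q\lambda$ with conditional probability at most $\frac12$. Iterating gives $\E(e^{c_qY_i/\lambda}|\mathscr F_{\sigma_i})\le2$. By the maximal inequality for supermartingales, $\sum_{i\le s}Y_i\lesssim_q\lambda(1+s+t)$ for all $s$, outside a set of measure $e^{-t}|I|$. Up to time $j$ there are at most $J_\lambda+1$ such intervals and $J_\lambda$ single steps between them.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Let $\eta=n^{-c/6}$ and $\lambda_l=2^{-l}\eta$, $l\ge0$. A \emph{tile} is a dyadic rectangle $I\times\omega$ of area one. Its \emph{amplitude} is $|a_I(N)|$, which is the same for all integers $N\in\omega$. Write $I\times\omega\le I'\times\omega'$ if $I\subseteq I'$ and $\omega'\subseteq\omega$. Let $\mathcal P_l$ consist of the maximal tiles of amplitude greater than $\lambda_l$. They are disjoint, so the corresponding functions $W_N1_I$ are orthogonal, and
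\[
 \sum_{P\in\mathcal P_l}|I_P|\le\lambda_l^{-2}\|f\|_2^2\le\lambda_l^{-2}2^n.
\]
For each $P\in\mathcal P_l$ fix $N_P\in\omega_P$. Apply Lemma \ref{lem:mart} to $a(N_P)$ on $I_P$, with $\lambda=4\lambda_l$ and $t=C(n+l+\log A)$. The exceptional sets have total measure at most $1/A$. Fix $x$ outside them and outside the set of Lemma \ref{lem:jump}, and fix $N$.

Let $P_j$ be the tile over $I_j(x)$ that contains the frequency $N$. Let $j_l$ be the least $j$ such that $P_j\le P$ for some $P\in\mathcal P_l$, or $M$ if there is none. Then $j_0\ge j_1\ge\cdots$, and $a_j(N)=0$ for $j<\min_lj_l$. The numbers $N$ and $N_P$ have the same binary digits from position $j_l$ on. So from that time on the increments of $T^N_jf(x)$ and $T^{N_P}_jf(x)$ agree up to a common sign.

Let $l\ge1$ and $j_l<j_{l-1}$. Every tile above some $P_j$ with $j<j_{l-1}$ has amplitude at most $2\lambda_l$. Thus $a(N_P)$, started at $I_P$, is bounded by $2\lambda_l$ before time $j_{l-1}$ and has no jump larger than $4\lambda_l$. The variation of $T^N_jf(x)$ on $[j_l,j_{l-1}-1]$ is therefore $O(\lambda_l(n+l+\log A))$, and the step into $j_l$ is at most $4\lambda_l$. The step into $j_0$ is at most $2A$, and on $[j_0,M]$ we use Lemmas \ref{lem:mart} and \ref{lem:jump} together. In total,
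\[
 \V_qf(x)\lesssim_q\eta(n+\log A)+A^9\eta^{-5}n^{1-c}\lesssim A^9n^{1-c/6}.\qedhere
\]
\end{proof}

\section{The variation theorem for characters}\label{sec:var}

\begin{theorem}\label{thm:var}
There is an absolute constant $c\in(0,1)$ with the following property. Let $(\Omega,\prob)$ be a finite probability space with a filtration $\mathscr F_0\subseteq\dots\subseteq\mathscr F_K$, where $\mathscr F_0$ is trivial. Let $\theta:\Omega\to\F_2^K$ and $\varphi:\Omega\to[-1,1]$, and put $m_j(\xi):=\E(\varphi(-1)^{\xi\cdot\theta}|\mathscr F_j)$. Then
\[
 \E\max_{\xi\in\F_2^K}\sum_{j<K}|m_{j+1}(\xi)-m_j(\xi)|\lesssim K^{1-c}.
\]
\end{theorem}

We assume throughout that $K$ is large, and $\log$ now has base $2$. In this section we reduce the theorem to a problem on nearly orthogonal subspaces.

Two results are quoted. By the Balog--Szemer\'edi--Gowers theorem \cite[Section 2.5]{TV}, a finite set $S$ with at least $|S|^3/R$ additive quadruples, $R\ge2$, has a subset $S'$ with $|S'|\ge R^{-C}|S|$ and $|S'+S'|\le R^C|S'|$. By \cite{GGMT}, a set $S'\subseteq\F_2^K$ with $|S'+S'|\le L|S'|$ is covered by $2L^{12}$ cosets of a subspace of cardinality at most $|S'|$.

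For a distribution $p$, let $H_2(p):=-\log\|p\|_2^2$ and $H_\infty(p):=-\log\|p\|_\infty$. Both increase under convolution, and $H_2\le2H_\infty$. The next lemma is the usual flattening argument; compare \cite{BG}.

\begin{lemma}\label{lem:flat}
There is an absolute integer $C_1\ge1$ as follows. If $p$ is a distribution on a finite $\F_2$-space and $\kappa=H_2(p*p)-H_2(p)$, then some subspace $V$ satisfies
\[
 \dim V\le H_2(p)+C_1(\kappa+1),\qquad H_\infty(p\bmod V)\le C_1(\kappa+1).
\]
\end{lemma}

\begin{proof}
Let $z=\|p\|_2^2$, $R=8\cdot2^{\kappa/2}$ and $S=\{R^{-2}z\le p\le Rz\}$. The part of $p$ above $Rz$ has mass at most $1/R$, and the part below $R^{-2}z$ has $\ell^2$ norm at most $z^{1/2}/R$. Since $\|p*p\|_2=8z^{1/2}/R$, Young's inequality gives $\|p1_S*p1_S\|_2\ge z^{1/2}/R$. So $S$ has at least $R^{-6}z^{-3}$ additive quadruples, and $R^{-2}\le z|S|\le R^2$. The two quoted results give a subspace $V$ with $|V|\le|S|$, one of whose cosets contains $R^{-C}|S|$ points of $S$. This coset has mass at least $R^{-C-4}$.
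\end{proof}

Fix $b:=\lfloor(\log K)/(56C_1)\rfloor$ and $\epsilon:=2^{-b}$. A random vector is \emph{spread} on a subspace $U\subseteq\F_2^K$ if it takes values in one coset of $U$, and each coset of each subspace $V\subseteq U$ has probability at most $2^{1-\epsilon\dim(U/V)}$.

\begin{lemma}\label{lem:dual}
Let $x,y$ be independent random points, and let $X(x)$ and $Y(y)$ be spread on $U$ and $U'$. If the dot product has rank greater than $\epsilon K$ on $U\times U'$, then
\[
 |\E f(x)g(y)(-1)^{X\cdot Y}|\le2K^{-1/2}\qquad\text{whenever }|f|,|g|\le1.
\]
\end{lemma}

\begin{proof}
Translate the law of $X$ to a distribution $p$ on $U$, and let $p_a$ be its $2^a$-fold convolution power. We claim that, for $V\subseteq U$ and $a\ge4C_1b$,
\begin{equation}\label{eq:descent}
 \dim(U/V)\le7H_\infty(p_a\bmod V)+10C_1/\epsilon.
\end{equation}
Suppose that $H_\infty(p_a\bmod V)\le h$. In $U/V$, one of the last $4C_1$ doublings before $a$ increases $H_2$ by at most $h/(2C_1)$. Lemma \ref{lem:flat} then gives $V'\supseteq V$ with
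\[
 \dim(V'/V)\le3h+C_1,\qquad H_\infty(p_{a-4C_1}\bmod V')\le h/2+C_1.
\]
After $b$ repetitions we reach $V''$ with $\dim(V''/V)\le6h+7C_1b$ and $H_\infty(p\bmod V'')\le\epsilon h+2C_1$. As $p$ is spread, $\dim(U/V'')\le h+3C_1/\epsilon$. This proves \eqref{eq:descent}.

Let $\tau_a:=\dim U-H_2(p_a)$. Applying Lemma \ref{lem:flat} to $p_a$ and then \eqref{eq:descent}, we get
\[
 \tau_a\le8C_1(\tau_a-\tau_{a+1}+1)+10C_1/\epsilon,\qquad a\ge4C_1b.
\]
So $\tau_{a+1}\le(1-\frac1{8C_1})\tau_a+3/\epsilon$, and $\tau_a\le\epsilon^3K+24C_1/\epsilon$ for $a=28C_1b$. Here $2^a\le K^{1/2}$. By Parseval's identity, $\sum|\hat p|^{2^{a+1}}=2^{\tau_a}$, the sum being over the characters of $U$. Hence at most $2^{\epsilon^2K/2}$ characters have $|\hat p|\ge1/K$.

Let $Y'$ be an independent copy of $Y$. The sum $Y+Y'$ induces any given character of $U$ with probability at most $2^{1-\epsilon^2K}$. By the Cauchy--Schwarz inequality, the square of the expression in the lemma is at most $\E|\hat p(Y+Y')|\le K^{-1}+2^{1-\epsilon^2K/2}$.
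\end{proof}

A \emph{node} is a time $j$ together with an atom $I$ of $\mathscr F_j$. The nodes form a tree. A \emph{chain} is a random increasing sequence $P=(P_j)_{j=0}^K$ of subspaces of $\F_2^K$, and chains are added termwise. For subspaces we write $\dim(S/P):=\dim(S+P)-\dim P$. The (non-symmetric) distance of chains is
\[
 \dist(F,P):=\E\min\{\dim Z:F_j\subseteq P_j+Z\text{ for all }j\}.
\]
It obeys the triangle inequality, and it is increasing and subadditive in $F$. If $F$ is generated by adjoining subspaces $S_1,S_2,\dots$ at times $j_1\le j_2\le\cdots$, then
\begin{equation}\label{eq:dist}
 \dist(F,P)=\E\sum_i\dim\big(S_i/(P_{j_i}+S_1+\dots+S_{i-1})\big).
\end{equation}
For ``$\le$'', let $Z$ be the sum of suitable complements in the $S_i$. For ``$\ge$'', note that $\dim(Z/(P_{j_i}+S_1+\dots+S_i))$ drops at step $i$ by at least the $i$th term.

A \emph{message} is a random variable with finitely many values. We shall produce messages by \emph{testing}. We go down the tree. At each node, its points are divided into groups according to the outcomes of earlier tests. A test splits one group into two, according to whether some event, called success, occurs.

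Suppose that every test succeeds with probability at least $2^{-\beta}$ in its group, where $\beta\ge1$, and that the expected number of successes is at most $z$. Record the gaps $g_1,g_2,\dots$ between consecutive successes, counted in tests. This message and the node determine the group. We have $\E\sum g_i\le2^\beta z$ and $\log g\le\beta+2^{1-\beta}g$, and the number of gaps has entropy $O(\max(z,\sqrt z))$. So the entropy of the message is
\begin{equation}\label{eq:code}
 \lesssim\max(z,\sqrt z)+\E\sum_i(1+\log g_i)\lesssim\beta\max(z,\sqrt z).
\end{equation}

\begin{lemma}\label{lem:spread}
For every $\theta:\Omega\to\F_2^K$ there are a chain $P$ and a message of entropy $O(\epsilon K\log K)$ as follows. The message and the node determine a partition of each node into groups. On each group at time $j$, the space $P_j$ is constant and $\theta$ is spread on $P_j^\perp$.
\end{lemma}

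\begin{proof}
Each group carries a subspace $P$, initially zero, such that the functional $\theta|_P$ is constant on the group. Suppose that, for some $S\supseteq P$ with $s=\dim(S/P)\ge1/\epsilon$, the restriction $\theta|_S$ takes some value with probability greater than $2^{-\epsilon s}$ in the group. Test for this value, and replace $P$ by $S$ on success. Pass to the next time when no test is possible. Then $\theta$ is spread on every group.

The numbers $s$ of the successful tests of a point add up to at most $K$, so there are at most $\epsilon K$ of them. For each success, record $s$ and the gap counted among the tests with the same $s$. As in \eqref{eq:code}, the entropy is $\lesssim\log K+\E\sum(\epsilon s+\log K)\lesssim\epsilon K\log K$.
\end{proof}

Let $\xi(x)$ attain the maximum in Theorem \ref{thm:var} at $x\in\Omega$. Let $s_j(x)$ be the sign of the $j$th increment, with $s_{-1}=s_K=0$, and put
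\[
 \gamma(j,x,y):=(s_{j-1}(x)-s_j(x))\,\varphi(y)(-1)^{\xi(x)\cdot\theta(y)}.
\]
The left side of the theorem equals $\int\gamma\,d\mu$, where $\mu$ is $\prob(I)^{-1}\prob\otimes\prob$ on $\{j\}\times I\times I$ for each node. We say that $x$ belongs to Alice and $y$ to Bob. For a chain $P$ of one player and a chain $Q$ of the other, the \emph{conflict} is the function of $(j,x,y)$ given by
\[
 \rho(P,Q):=\dim(Q_j^\perp/P_j)=\dim(P_j^\perp/Q_j).
\]
It is the rank of the dot product on $P_j^\perp\times Q_j^\perp$, and it decreases as $j$, $P$ or $Q$ increases.

Let $P^\infty$ and $Q^\infty$ be the chains given by Lemma \ref{lem:spread} for Bob's $\theta$ and Alice's $\xi$, and let
\[
 \Gamma_0:=\{\rho(P^\infty,Q^\infty)\le\epsilon K\}.
\]
By Lemma \ref{lem:dual}, applied to each pair of groups, the complement of $\Gamma_0$ contributes $O(K^{1/2})$. It remains to bound $\val_0:=|\int_{\Gamma_0}\gamma\,d\mu|$, which we may assume to be positive.

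\section{Operations on matchings}\label{sec:match}

We shall split the integral into rectangles on which $(-1)^{\xi\cdot\theta}$ is a product of a function of $x$ and a function of $y$. The players achieve this by disclosing messages. After $\nu$ disclosures, each player has the probability space $\Omega\times[0,1]^\nu$. The new coordinates are called \emph{seeds}. Only finitely many subsets of each seed are used, so the spaces are in effect finite, and we ignore null sets.

The \emph{class} of a point consists of its seeds and the values of all messages disclosed by its owner. Let $H$ be the sum of the entropies of all disclosed messages. A chain $P$ is \emph{described} by some messages if these, the class and the node at time $j$ determine $P_j$. It is \emph{known} if no undisclosed message is needed.

A \emph{box} consists of a connected set $R$ of nodes with a top node $I_R$, a union $X$ of Alice's classes, a union $Y$ of Bob's classes, and a number $\kappa>0$, such that
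\[
 \kappa/4\le\prob(X|I),\ \prob(Y|I)\le\kappa,\qquad I\in R.
\]
Its \emph{cells} are the sets $\{j\}\times(X\cap I)\times(Y\cap I)$, $I\in R$. A \emph{matching} is a finite family of boxes in which any two boxes with a common node have disjoint sets $X$ and disjoint sets $Y$. It defines
\[
 \mu:=\frac{4^\nu}{\kappa\,\prob(I)}\prob\otimes\prob\ \text{ on each cell},\qquad G:=\sum_{\text{boxes}}\kappa\,\prob(I_R).
\]
Each player visits at most $G$ boxes in expectation. Initially there is one box, with all nodes, $X=Y=\Omega$ and $\kappa=1$; this gives the measure $\mu$ of the previous section.

\begin{lemma}[Disclosure]\label{lem:disclose}
Whenever messages are disclosed, we can add one seed for each player and replace the matching by a new one, so that the following hold.
\begin{enumerate}
\item Each new box lies in an old one, and the new $\mu$ projects onto the old $\mu$.
\item Each new $X$ or $Y$ is the product of a single class, taken before the new seed is added, and a set of values of the new seed. In particular, the chains described by the disclosed messages become constant on cells.
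\item $G\lesssim1+H$, with an absolute constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Refine the classes by the messages. For each class $a$, cut the nodes with $\prob(a|I)>0$ into connected regions, starting a new region when $\prob(a|I)$ is no longer within a factor $2$ of its value at the top. On a region, $\prob(a|I)\in[\kappa_a/4,\kappa_a]$ for some $\kappa_a$. Let $z$ be the ratio of the values of $\prob(a|\cdot)$ at the exit from a region (or at time $K$) and at its top. Conditionally on $a$ and the top, $\E z^{-1}\le1$. Also $\ln z\ge1-z^{-1}+\frac16 1_{z\notin[1/2,2]}$. Summing, the expected number of exits is at most six times the mutual information of the class and $\mathscr F_K$. This information is at most $H$, since the seeds are independent of $\Omega$.

For an old box $(R,X,Y,\kappa)$ and classes $a\subseteq X$, $a'\subseteq Y$, take all non-empty intersections $R'$ of $R$ with a region of $a$ and a region of $a'$. The new boxes are
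\[
 \Big(R',\ a\times E,\ a'\times E',\ \frac{\kappa_a\kappa_{a'}}{4\kappa}\Big),\qquad |E|=\frac{\kappa_{a'}}{4\kappa},\quad|E'|=\frac{\kappa_a}{4\kappa}.
\]
For a fixed $a$ and a fixed node, the lengths $|E|$ add up to at most $1$. Choose the sets $E\subseteq[0,1]$ in the order of the times of the top nodes. An earlier box that shares a node with $R'$ contains its top, so we can keep $E$ disjoint from the sets of all such boxes with the same $a$. Do the same for $E'$. Now (1) and (2) are immediate.

Let $G'$ be the $4^{-\nu}\mu$-measure of the top cells, so $G/16\le G'\le G$. At each node, the marginals of $4^{-\nu}\mu$ are at most $\prob$. A new top is an old top or the top of a region. Hence $G'_{\rm new}\le\frac14G'_{\rm old}+C(1+H)$, and (3) follows by induction.
\end{proof}

We also keep a set $\Gamma$ of triples, initially $\Gamma_0$. At a disclosure it is replaced by its preimage in the union of the new cells. Otherwise it changes only by imposing conditions of the form $\rho(P,Q)\le u$ or $\rho(P,Q)>u$. Put
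\[
 \val:=\Big|\int_\Gamma\gamma\,d\mu\Big|,\qquad\len:=\mu(\text{union of the cells that meet }\Gamma).
\]
A disclosure preserves $\val$, and $\len$ never increases. Initially $\len\le K+1$.

\begin{lemma}\label{lem:close}
Suppose that $\Gamma$ is a union of cells, and that $(\xi(x)+\xi(x'))\cdot(\theta(y)+\theta(y'))=0$ whenever $(j,x,y)$ and $(j,x',y')$ lie in the same cell of $\Gamma$. Then $\val^2\lesssim4^\nu G\len$.
\end{lemma}

\begin{proof}
Fix a box. Since conflicts are monotone in time, the nodes whose cells lie in $\Gamma$ meet each branch of the tree in an interval. They thus split into connected sets $R'$ with disjoint tops. Fix one, with top $I$. On $(X\cap I)\times(Y\cap I)$ we can write $\varphi(y)(-1)^{\xi\cdot\theta}=f(x)g(y)$ with $|f|,|g|\le1$. The martingale $g_j:=\E(g1_{Y\cap I}|\mathscr F_j)$ is bounded by $\kappa$ on $R'$. Summation by parts and $\prob(X|J)\le\kappa$ bound the contribution of $R'$ to $4^{-\nu}\val$ by
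\[
 2\kappa\,\prob(I)+\E\sum\nolimits'|g_{j+1}-g_j|,
\]
where $\sum'$ runs over the steps with both ends in $R'$. Let $\psi$ be the convex function equal to $t^2$ on $[-\kappa,\kappa]$ and to $2\kappa|t|-\kappa^2$ elsewhere. Then $\E\sum'|g_{j+1}-g_j|^2\le\E\psi(g_K)\le2\kappa^2\prob(I)$. So the contribution is $\lesssim(\kappa\prob(I))^{1/2}(\sum_{J\in R'}\kappa\prob(J))^{1/2}$. Sum over $R'$ and the boxes by the Cauchy--Schwarz inequality.
\end{proof}

Let $P$ and $Q$ be chains of different players. We say that $(P;Q)$ has \emph{size at most $d$} if the owner of $P$ has a chain $C$, the \emph{envelope}, with
\[
 Q_j^\perp\subseteq C_j\ \text{ on }\Gamma,\qquad\dist(C,P)\le d.
\]
This persists when $P$ or $Q$ is enlarged, when $\Gamma$ is reduced, and under disclosures. The pair $(0;0)$ has size at most $K$. Our aim is a pair of much smaller size whose chains are still close to $P^\infty$ and $Q^\infty$.

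The first operation lowers conflicts. It is a linear analogue of the protocol of Babai, Frankl and Simon \cite{BFS} for set disjointness.

\begin{lemma}\label{lem:thin}
Let $P,C,P^+$ be chains of one player with $\dist(C,P)\le d$. Let $t,u>0$, $\beta\ge1$ and $z=d/u$. There is a chain $F$ with $\dist(F,P^+)\le tz$, described by the messages for $P$ and $C$ and one further message of entropy $O(\beta\max(z,\sqrt z))$, such that for every chain $Q$ of the other player the set
\begin{equation}\label{eq:fail}
 \{Q_j^\perp\subseteq C_j,\ \rho(P^+,Q)\le t,\ \rho(P+F,Q)>u\}
\end{equation}
has relative measure at most $2^{-\beta}$ in every cell.
\end{lemma}

\begin{proof}
Start with $F=0$ and with the groups defined by the class and the messages for $P$ and $C$. Suppose that, on a group at time $j$, a subspace $S\subseteq C_j$ has $\dim(S/(P_j+F))>u$, and the event $\dim(S/P_j^+)\le t$ has probability at least $2^{-\beta}$. Test this event, and adjoin $S$ to $F$ on success. Pass to the next time when no test is possible.

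By \eqref{eq:dist} and $\dist(F,P)\le d$, the expected number of successes is at most $z$. The bounds for the distance and the entropy follow from \eqref{eq:dist} and \eqref{eq:code}. For the last claim, fix the point of the other player and take $S=Q_j^\perp$.
\end{proof}

Let $B$ be a large absolute constant, to be fixed later. We use the lemma through the following procedure, called \emph{thinning of order $k\ge1$ with budget $N\ge1$}. Its input is a pair $(P;Q)$ of size at most $d$, and a \emph{reference} chain $P^+$ with $\rho(P^+,Q)\le t$ on $\Gamma$. For $a=0,1,\dots$, apply Lemma \ref{lem:thin} with
\[
 \beta=(a+1)4^kB,\qquad u=16^aB^{3k}d/N.
\]
If the part of $\Gamma$ where $\rho(P+F,Q)>u$ has value at least $2^{-k}\val$, replace $\Gamma$ by this part and go to the next $a$. Otherwise remove this part from $\Gamma$ and stop. The procedure stops because the spaces are finite. We call the final $a$ its \emph{excess}. Then
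\begin{equation}\label{eq:thin}
 \rho(P+F,Q)\le u=16^aB^{3k}d/N\ \text{ on }\Gamma,\qquad\dist(F,P^+)\le tN.
\end{equation}
For large $B$, the messages of all attempts have total entropy at most $2^{-k}N$. The value is multiplied by at least $(1-2^{-k})2^{-ka}$. If $a\ge1$, the new $\Gamma$ lies in a set \eqref{eq:fail} of relative measure at most $2^{-a4^kB}$ in every cell.

The second operation passes a bound for the size to the other player.

\begin{lemma}\label{lem:swap}
If $P$ is constant on cells and $\rho(P,Q)\le u$ on $\Gamma$, then $(Q;P)$ has size at most $uG$, with an envelope described by the messages for $Q$.
\end{lemma}

\begin{proof}
In each box visited, the owner of $Q$ adjoins $P_j^\perp$ to the envelope at the first time, if any, when $\rho(P,Q)\le u$. Apply \eqref{eq:dist}.
\end{proof}

The third operation is the source of the gain.

\begin{lemma}\label{lem:gain}
For $\delta\in(0,1)$ there is a constant $\Lambda_0=\Lambda_0(\delta,B)$ as follows. Let $1+H\le N$. Let $(P;Q)$ have size at most $d$, where $P$ and the envelope $C$ are known chains of Bob. Let $P^+\supseteq P$ and $\rho(P^+,Q)\le t$ on $\Gamma$. After two disclosures of total entropy at most $\Lambda_0N$, and a reduction of $\Gamma$ that keeps half of the value, one of the following holds.
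\begin{enumerate}
\item There is a chain $Q'$, described by the messages for $Q$, with $\dist(Q',Q)\le\delta d$, such that $(P^+;Q')$ has size at most $2\delta d+\Lambda_0Nt$ with a known envelope.
\item Once the messages for $P^+$ and $Q$ have been disclosed, $\len$ is at most $2^{-B}$ times its value before this operation.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r=\lceil2^{B+1}/\delta\rceil$, let $M\ge1/\delta$ be large, and put $u_l=dN^{-1}M^{-2l}$. For $1\le l\le r$, let $F^l$ be given by Lemma \ref{lem:thin} with $u=u_l$ and $\beta=B+1$. Put $P^*:=P^++\sum_lF^l$. Then $\dist(P^*,P^+)\le\Lambda_0Nt$ if $\Lambda_0$ is large. Let $\mathcal A$ be the union of the cells that now meet $\Gamma$. Choose $l$ so that
\begin{equation}\label{eq:gap}
 \mu\big(\mathcal A\cap\{u_{l+1}<\rho(P^*,Q)\le u_l\}\big)\le\mu(\mathcal A)/r.
\end{equation}
Disclose the message for $P':=P+F^l$. Now $1+H\lesssim Bd/u_l$.

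In a cell, call a point $x$ of Alice \emph{near} if $Q_j^\perp\subseteq C_j$ and $\rho(P',Q)\le u_l$. Call it \emph{good} if, in addition, $\rho(P^*,Q)>u_{l+1}$ for at most a fraction $\delta$ of Bob's points in the cell. Bob builds a known chain $C'\supseteq P'$ as follows. In each cell that he visits, as long as some good $x$ has
\[
 v:=\dim(Q_j(x)^\perp/C'_j)>u_l/M,
\]
he adjoins $Q_j(x)^\perp$. By \eqref{eq:dist}, the expected sum of these numbers $v$ is at most $d$. Modulo $P^*_j$ as well, the dimension adjoined is at most $\min(v,\rho(P^*,Q))$. Its conditional expectation, given Bob's class and the node, is at most $u_{l+1}+\delta v\le2\delta v$; here we use that his latest seed is independent of everything before it. Hence $\dist(C',P^*)\le2\delta d$.

Disclose an empty message, so that $C'$ becomes constant on cells. Split $\Gamma$ according to whether $\rho(C',Q)\le u_l/M$, and keep a part with at least half of the value.

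If the inequality holds on this part, let $Q'$ be the envelope that Lemma \ref{lem:swap} gives for $(Q;C')$. Then $(Q'_j)^\perp\subseteq C'_j$ on $\Gamma$, and $\dist(Q',Q)\le u_lG/M\lesssim Bd/M$. For large $M$ this is (1).

Otherwise $\Gamma$ lies in the union of two subsets of $\mathcal A$. The first is given by \eqref{eq:fail} for $F^l$. The second consists of the triples in which $x$ is near but not good. As $\rho(P^*,Q)\le\rho(P',Q)$, it has measure at most $\mu(\mathcal A)/(r\delta)$ by \eqref{eq:gap}. So each has measure at most $2^{-B-1}\mu(\mathcal A)$. Both are unions of cells once $P^+$ and $Q$ are constant on cells, which gives (2).
\end{proof}

\section{The iteration}\label{sec:it}

We want to apply Lemma \ref{lem:gain} a number of times proportional to $\log K$. The difficulty is that the distance to $P^\infty$ and $Q^\infty$ created at one step would soon exceed the size. We therefore work at many levels of precision at once. A chain of level $k$ has a long message, which is disclosed with a delay of $2^k$ rounds. It is so precise that it can be used for $8\cdot2^k$ rounds, and by then chains of higher levels can replace it.

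Put $\Theta:=2^{17}$ and $\delta:=B^{-50}\Theta^{-34}$. Let $\Lambda\ge\max(\Theta,7\Lambda_0(\delta,B))$ be a large constant depending on $B$. Let $n=2^{k_*}$ be the largest power of two with $\Lambda^{4n}\le1/\epsilon$. There will be $n$ rounds.

Chains of odd level belong to Bob, and those of even level to Alice. For $1\le k\le k_*$ and $i\ge1$, we construct a chain $F_{k,i}$ in round $i$ and a chain $F'_{k,i}$ in round $i+2^k$, provided that these rounds exist. We call them \emph{pieces} of level $k$, with \emph{period} $[i+2^k,i+8\cdot2^k]$. Their messages are disclosed in round $i+2^k$.

For $1\le k\le k_*$ and $i\ge1$, let $D_k(i)$ be the sum of the pieces of levels $k,k+2,k+4,\dots$ whose periods contain $[i+2^k,i+3\cdot2^k]$. Here a primed piece is included only if it was constructed before round $i$. Thus $D_k(i)$ is defined as soon as $F_{k,i}$ is, and it is known after round $i+2^k$. Let $D'_k(i):=D_k(i)+F'_{k,i}$. For $k>k_*$ and $i\ge1$, let $D_k(i)$ be $P^\infty$ or $Q^\infty$ according to the parity of $k$. For $i\le0$ all these chains are zero. Comparing periods shows that
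\begin{equation}\label{eq:nest}
 D_{k+4}(i_k)\subseteq D_k(i),\quad D'_{k+3}(i_k)\subseteq D_{k+1}(i),\qquad i_k:=i-17\cdot2^k.
\end{equation}

The construction will provide numbers $u_{k,i}$ and $d_{k,i}$ such that
\begin{gather}
 \rho(D_k(i),D_{k+1}(i))\le u_{k,i}\quad\text{on }\Gamma,\label{eq:u}\\
 (D_k(i);D'_{k-1}(i))\text{ has size at most }d_{k,i},\label{eq:d}
\end{gather}
with an envelope described by the messages due by round $i+2^k$. We start with $u_{k_*+1,i}=\epsilon K$, and with $d_{k,i}=K$ for $i\le0$. Round $i$ consists of four steps.
\begin{enumerate}
\item[(a)] For $k=k_*,\dots,1$, the pair $(D_{k+4}(i_k);D_{k+1}(i))$ has size at most $d_{k+4,i_k}$ by \eqref{eq:nest}, and its first chain and envelope are known. Apply thinning of order $k$ with budget $\Lambda^{i+2^k}$, reference $D_{k+2}(i)$ and $t=u_{k+1,i}$. Let $F_{k,i}$ and $u_{k,i}$ be the resulting $F$ and $u$. Then \eqref{eq:u} holds by \eqref{eq:nest}.
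\item[(b)] Apply Lemma \ref{lem:gain} to $(D_5(i-34);D_2(i))$, with $d=d_{5,i-34}$, $P^+=D_1(i)$, $t=u_{1,i}$ and $N=7\Lambda^{i-1}$. In case (1), put $D'_0(i)=Q'$ and $d_{1,i}=2\delta d+\Lambda^iu_{1,i}$. In case (2), call the round \emph{bad}, and put $D'_0(i)=D_2(i)$ and $d_{1,i}=d$.
\item[(c)] For each $k\ge1$ with $h:=i-2^k\ge1$, apply thinning of order $k$ with budget $\Lambda^i$ to the pair $(D_k(h);D'_{k-1}(h)+D_{k+1}(h))$, which has size at most $d_{k,h}$. Use the reference $D_{k+2}(h)$ and $t=u_{k+1,h}$. Let $F'_{k,h}$ be the result.
\item[(d)] Disclose the messages of all attempts made for the pieces $F_{k,h}$ and $F'_{k,h}$ with $h+2^k=i$.
\end{enumerate}
Round $i$ discloses entropy at most $3\Lambda^i$. So afterwards $1+H\le7\Lambda^i$, as the next step (b) requires, and $G\lesssim\Lambda^i$. At the end of the round, Lemma \ref{lem:swap} and \eqref{eq:thin} give \eqref{eq:d} for each $(k+1,h)$ from (c), with
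\begin{equation}\label{eq:rec}
 d_{k+1,h}=C\,16^aB^{3k}d_{k,h}+\dist(D'_{k-1}(h),D_{k+1}(h)),
\end{equation}
where $a$ is the excess of that thinning. This completes the construction.

Let $\Pi_i$ be the product of the factors $16^a$ over all thinnings in the rounds up to $i$, and of a factor $1/\delta$ for each bad round among them. Put $e_i:=K\Theta^{-i}\Pi_i$.

\begin{lemma}\label{lem:est}
If $B$ is large and $\Lambda$ is large in terms of $B$, then, whenever these quantities are constructed,
\begin{equation}\label{eq:claim}
 d_{k,i}\le B^{2k^2}K\Theta^{-i}\Pi_{i+2^k-1}.
\end{equation}
Moreover, $\dist(D_1(i),P^\infty)\le e_i$ and $\dist(D'_0(i),Q^\infty)\le2e_i$.
\end{lemma}

\begin{proof}
We use induction in the order of the construction; \eqref{eq:claim} is clear for $i\le0$. By \eqref{eq:thin} and \eqref{eq:claim} for $d_{k+4,i_k}$, there is a constant $L=L(B)\ge1$ with
\[
 u_{k,i}\le L^{2^k}\Lambda^{-i-2^k}e_i,\qquad1\le k\le k_*.
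\]
The \emph{error} of $F_{k,i}$ or $F'_{k,i}$ is its distance to its reference $D_{k+2}(i)$. By \eqref{eq:thin}, it is at most
\[
 u_{k+1,i}\Lambda^{i+2^k}\le(L^2/\Lambda)^{2^k}e_i.
\]
For $k=k_*$ this uses $\epsilon\le\Lambda^{-4n}$. Call $F_{m,h}$ or $F'_{m,h}$ \emph{alive} at $i$ if $h\le i\le h+8\cdot2^m$. For large $\Lambda$, the errors of all pieces alive at $i$ add up to at most
\begin{equation}\label{eq:alive}
 \sum_{m\ge1}18\cdot2^m(\Theta^8L^2/\Lambda)^{2^m}e_i\le e_i.
\end{equation}

The reference $D_{m+2}(h)$ of a living piece is $P^\infty$, $Q^\infty$, or a sum of living pieces of higher levels, since their periods extend to $h+12\cdot2^m$. In a sum of living pieces of one player, replace the pieces by their references, level by level. Each error is paid at most once. So $\dist(D_1(i),P^\infty)\le e_i$ and $\dist(D_2(i),Q^\infty)\le e_i$.

In the same way we obtain
\begin{equation}\label{eq:close}
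 \dist(D'_k(i),D_{k+2}(i))\le e_i,\qquad1\le k\le k_*-2,
\end{equation}
by replacing only the pieces that are not summands of $D_{k+2}(i)$. We must check that this ends inside $D_{k+2}(i)$. We claim that every piece met has a period beginning by $i+2^{k+2}$. This holds for the summands of $D'_k(i)$. Let a piece with indices $(m,h)$ have this property without being a summand of $D_{k+2}(i)$. Then either $m=k$, or $m\ge k+2$ and $h+8\cdot2^m<i+3\cdot2^{k+2}$, in which case $h+5\cdot2^m<i$. In both cases $m+2\le k_*$ and $h+2^{m+2}\le i+2^{k+2}$. So its reference is a sum of pieces with the same property. As the levels increase, the process ends, and \eqref{eq:close} follows from \eqref{eq:alive}.

In step (b), \eqref{eq:claim} gives $\delta d_{5,i-34}\le K\Theta^{-i}\Pi_{i-1}$. Hence $d_{1,i}\le3e_i$ whether or not the round is bad, and $\dist(D'_0(i),D_2(i))\le e_i$. This proves \eqref{eq:claim} for $k=1$, and the last assertion of the lemma. Finally, the distance in \eqref{eq:rec} is at most $e_h$, which gives \eqref{eq:claim} for $d_{k+1,h}$.
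\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{thm:var}]
After round $n$, let $Q:=D'_0(n)$, and let $C$ be the envelope of $(D_1(n);Q)$. By Lemma \ref{lem:est}, $\dist(C,P^\infty)+\dist(Q,Q^\infty)\lesssim e_n$. We make one last disclosure, consisting of the following messages.

First, all remaining messages of the pieces and the two messages of Lemma \ref{lem:spread} are disclosed. Their entropy is $O(n\Lambda^{2n}+\epsilon K\log K)=O(e_n)$. Second, Bob lists, for $j=0,\dots,K$, the values of $\theta$ on a basis of $C_j$ modulo $C_{j-1}+P^\infty_j$. Alice does the same with $\xi$, $Q$ and $Q^\infty$. By \eqref{eq:dist}, these binary strings have expected length, and hence entropy, $O(e_n)$.

Now $\Gamma$ is a union of cells. On each of them $\xi|_{Q_j}$ and $\theta|_{C_j}$ are constant, and $Q_j^\perp\subseteq C_j$. Lemma \ref{lem:close} applies with $\nu=3n+1$ and gives
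\[
 \val^2\lesssim64^ne_n\len.
\]
On the other hand, $\frac12\prod_{k\ge1}(1-2^{-k})^2\ge\frac1{25}$, so $\val\ge25^{-n}2^{-\sum ka}\val_0$. The sum runs over all thinnings, with $k$ the order and $a$ the excess. Write the final value of $\len$ as $(K+1)2^{-\sigma}$, and let $n_{\rm bad}$ be the number of bad rounds. Since $64\cdot25^2\le\Theta/2$, we obtain
\begin{equation}\label{eq:final}
 \val_0^2\lesssim2^{-n}K^2\cdot2^{-\sigma}\,2^{\sum(2k+4)a}\,\delta^{-n_{\rm bad}}.
\end{equation}

It remains to pay for the excesses and the bad rounds. Consider a thinning of order $k$ and excess $a\ge1$ in round $i$. It confines $\Gamma$ to a set \eqref{eq:fail}. This set is a union of cells after round $i+2^{k+2}$, or after the last disclosure if there is no such round. By then $\len$ has decreased by the factor $2^{-a4^kB}$. For rounds in one residue class modulo $2^{k+3}$, these decreases take place in disjoint stretches of the construction, so they multiply. There are at most two thinnings of order $k$ per round. Hence their excesses add up to at most
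\[
 2\cdot2^{k+3}\sigma/(4^kB)=2^{4-k}\sigma/B.
\]
Likewise $n_{\rm bad}\le8\sigma/B$, by Lemma \ref{lem:gain}(2). Thus
\[
 \sum(2k+4)a+n_{\rm bad}\log(1/\delta)\le C\frac{\log B}{B}\,\sigma\le\sigma,
\]
once $B$ is fixed large enough. Now \eqref{eq:final} gives $\val_0\lesssim2^{-n/2}K$. Since $n\gtrsim\log K$, Theorem \ref{thm:var} is proved, and with it Theorem \ref{thm:dom}.
\end{proof}

\section{Consequences for weighted inequalities and convergence}\label{sec:cor}

Let $\alpha<1$ and $\Phi$ be as in Theorem \ref{thm:dom}. Let $[w]_{A_1}$ be the least constant such that $\ave{w}_Q\le[w]_{A_1}w$ almost everywhere on every dyadic interval $Q$.

\begin{corollary}\label{cor:weight}
For $q>2$, $w\in A_1$ and $\lambda>0$,
\[
 w(\{\V_qf>\lambda\})\le C_q[w]_{A_1}^3\int_0^1\Phi(|f|/\lambda)\,w.
\]
\end{corollary}

\begin{proof}
The argument is standard, and we make no attempt to optimize the power of $[w]:=[w]_{A_1}$. Let $\lambda=1$, and let $Z$ be the integral on the right. If $\|f\|_{\Phi,Q}>2^{-l}$, then $w(Q)\le[w]\int_Q\Phi(2^l|f|)w$. So, for $l\ge0$, the union $\Omega_l$ of these intervals satisfies $w(\Omega_l)\lesssim[w](1+l)2^lZ$.

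Let $g_l$ be the sum of $1_Q$ over the $Q\in\mathcal S$ with $2^{-l-1}<\|f\|_{\Phi,Q}\le2^{-l}$. Since $w(Q)\le2[w]w(E(Q))$, expanding the square gives $\|g_l\|_{L^2(w)}^2\lesssim[w]^2w(\Omega_{l+1})$. Outside $\Omega_0$, Theorem \ref{thm:dom} gives $\V_qf\le C_q\sum_l2^{-l}g_l$, and this sum has squared $L^2(w)$ norm $O([w]^3Z)$. Chebyshev's inequality finishes the proof.
\end{proof}

\begin{corollary}
The Walsh--Fourier partial sums have the following properties.
\begin{enumerate}
\item If $f\in L(\log L)^\alpha$, then $S_Nf\to f$ almost everywhere.
\item $\big\|\sup_N|S_Nf|\big\|_{L^{p,\infty}}\lesssim(p-1)^{-\alpha}\|f\|_p$ for $1<p\le2$.
\item If $f\in L^1$, then $S_Nf=o((\log N)^\alpha)$ almost everywhere.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) follows from Corollary \ref{cor:weight} with $w=1$ and the density of the Walsh polynomials.

For (2), split $f$ at height $\lambda$. For the large part, use the same corollary and the bound $\Phi(t)\lesssim(p-1)^{-\alpha}t^p$ for $t\ge1$. For the small part, use the $L^2$ boundedness of $\sup_N|S_N\cdot|$ \cite{Bi}.

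For (3), let $\|f\|_1\le1$. The sums $S_Nf$ with $N\le2^n$ depend only on the averages of $f$ on intervals of length $2^{-n}$, which are bounded by $2^n$. Apply Proposition \ref{prop:local} with $n=2^i$ and $A=i^2$, and then the Borel--Cantelli lemma. As $\alpha_0<\alpha$, the claim follows.
\end{proof}

\end{document}
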